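\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Lem}{Lemma}
\newtheorem{The}{Theorem}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{prob}{Problem}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\ma}{\mathfrak a}
\newcommand{\mb}{\mathfrak b}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\Av}{\mathop{\mathbb E}}

\title[Strong property (T) over group algebras]
{Strong property (T) for elementary groups\\ over polycyclic group algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a finite field and $H$ a virtually polycyclic group of
Hirsch length $m$. We prove that for $n\ge 25\cdot 4^m$ the elementary
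group $E(n,k[H])$ has Lafforgue's strong property (T) with respect to
all Banach spaces of non-trivial type. The same holds over iterated
skew Laurent algebras. As an application, we obtain a non-linear group
with strong Banach property (T) that maps onto finite simple groups of
unbounded rank. The resulting Cayley graphs are expanders with respect
to every Banach space of non-trivial type.
\end{abstract}

\maketitle

\begin{flushright}
{\it Gutta cavat lapidem}\\
Ovid
\end{flushright}

\section{Introduction}

Kazhdan's property (T) says that the projection onto invariant vectors
can be approximated by elements of the group ring, uniformly over all
unitary representations. Vincent Lafforgue \cite{La1,La2} found that
for some groups unitarity is not needed. His {\bf strong property (T)}
allows representations whose norms grow at a small exponential rate.
His {\bf strong Banach property (T)} allows, in addition, any Banach
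space of non-trivial type. These properties have been used to construct
expanders that do not embed in such spaces \cite{La2}, and in the work
on Zimmer's conjecture \cite{BFH}.

The standard examples come from locally compact groups and buildings.
Lafforgue, Benben Liao, Tim de Laat and Mikael de la Salle established
strong property (T) for simple groups of higher rank
\cite{La1,La2,Liao,LS1}. De la Salle extended it to all their lattices
\cite{S1}, and Jean L\'ecureux, de la Salle and Stefan Witzel treated
cocompact lattices on $\tilde A_2$-buildings \cite{LSW}.

For the usual property (T) there is also an algebraic route. Yehuda
Shalom and Leonid Vaserstein \cite{Sh1,Sh2,V2} proved it for the
elementary groups $E(n,R)$, $n\ge3$, over finitely generated commutative
rings. Mikhail Ershov and Andrei Jaikin-Zapirain \cite{EJ} removed
commutativity. Non-commutative rings matter because they can map onto
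matrix algebras of unbounded size. Martin Kassabov \cite{Ka} used this
to make finite simple groups of unbounded rank into expanders.
Two questions arise.
\par\smallskip
$\bullet$ Can elementary groups over non-commutative rings with matrix
quotients of unbounded size have strong property (T)?
\par\smallskip
$\bullet$ Can finite simple groups of unbounded rank be expanders with
respect to {\it all\/} Banach spaces of non-trivial type?
\par\smallskip
The closest published results known to us are those of Izhar Oppenheim.
In \cite{O1} he proves {\it robust\/} Banach property (T) for
$E(n,\F_q[t_1,\ldots,t_m])$ with $q$ large. There the generators must
act with norms close to $1$. For isometric actions on Banach spaces
see also Masato Mimura \cite{Mi} and \cite{O2,LS2}.

We answer both questions in the affirmative. Fix a finite field
$k=\F_q$. A {\it skew Laurent algebra of length\/} $m$ is the last term
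of a chain
$$ R_0=k,\qquad R_i=R_{i-1}[x_i^{\pm1};\sigma_i],\quad 1\le i\le m, $$
where $\sigma_i$ is a $k$-automorphism of $R_{i-1}$ and
$x_iax_i^{-1}=\sigma_i(a)$.

\begin{The}\label{main}
Let\/ $R$ be a\/ $k$-algebra containing a skew Laurent algebra\/ $R_m$
of length\/ $m$, and finitely generated both as a left and as a
right\/ $R_m$-module. For every\/ $n\ge25\cdot4^m$ the group\/ $E(n,R)$
has strong property {\rm(T)} with respect to every class of Banach
spaces of non-trivial type.
\end{The}

\begin{Cor}\label{poly}
The conclusion holds for\/ $R=k[H]$, where\/ $H$ is any virtually
polycyclic group of Hirsch length\/ $m$.
\end{Cor}

\begin{Cor}\label{exp}
Let\/ $H$ be the integral Heisenberg group, $p$ a prime, and\/
$n\ge1600$. The group\/ $E(n,\F_p[H])$ is not linear over any field. It
maps onto\/ $\SL(nd,\F_{p^e})$ for all\/ $e\ge1$ and all\/
$d\mid p^e-1$. The Cayley graphs of these quotients, with respect to
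the images of a finite generating set, are expanders with respect to
every Banach space of non-trivial type.
\end{Cor}

As in \cite{Sh1}, we adjoin one variable at a time. As in
\cite{La2,O2,LS2}, the analytic input is an estimate in Heisenberg
groups. Three difficulties have to be overcome.
\par\smallskip
$\bullet$ The constant $C$ in the bound $\|\pi(g)\|\le Ce^{s|g|}$ is
arbitrary, and averaging over polynomials of degree $D$ in the new
variable costs $K^D$, with $K$ depending on $C$. We meet this cost
with a chain of $D$ Heisenberg estimates.
\par\smallskip
$\bullet$ This argument needs two commuting auxiliary groups. Over a
non-commutative ring they act on opposite sides of a matrix, whereas
the last step of the proof needs one side free. We resolve this by
running two commuting copies of the construction.
\par\smallskip
$\bullet$ Bounded generation is not available, and distances are not
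preserved. Instead we take powers of one element, which factors in two
ways through elements commuting with large elementary subgroups.
\par\smallskip
Sections 2 and 3 fix notation and collect preliminary facts. The
Heisenberg estimates are proved in \S~4 and applied to one variable
in \S~5. The inductive step occupies \S\S~6 and 7, and ends with
Theorem~\ref{radical}. In \S~8 we pass from unipotent radicals to the
whole group, and in \S~9 we deduce Theorem~\ref{main} and its
corollaries. Section 10 lists what our method leaves open.


\section{Averages}

Fix $c_0\ge1$ and $0<\alpha\le1/2$. Let $\cE$ be the class of complex
Banach spaces $X$ such that
\begin{equation}\label{fourier}
\Av_{\psi\in\widehat A}\Big\|\Av_{a\in A}\psi(a)\xi(a)\Big\|^2\le
c_0^2|A|^{-2\alpha}\Av_{a\in A}\|\xi(a)\|^2
\end{equation}
for all finite abelian groups $A$ and all $\xi:A\to X$. Here $\Av$ is
the arithmetic mean. By Bourgain's Hausdorff--Young inequality
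\cite{Bo}, see also \cite{La2}, every class of non-trivial type is
contained in $\cE$ for suitable $c_0,\alpha$. So it is enough to treat
$\cE$. This class contains the Hilbert spaces and is closed under duals
and finite $\ell^2$-sums.

Let $\Gamma$ be a group with a finite symmetric generating set and word
length $|\cdot|$. For $s>0$ and $C\ge1$, let $\cA=\cA_{s,C}(\Gamma)$ be
the completion of $\C\Gamma$ in the norm $\sup\|\pi(\cdot)\|$, where
$\pi$ runs over the representations on spaces from $\cE$ with
$\|\pi(g)\|\le Ce^{s|g|}$. By duality, $g\mapsto g^{-1}$ extends to an
isometric linear anti-automorphism $a\mapsto a^*$ of $\cA$.
A homomorphism $\phi:\Gamma'\to\Gamma$ with
$|\phi(g)|\le\lambda|g|+\lambda'$ extends continuously to
\begin{equation}\label{functor}
\cA_{\lambda s,\,Ce^{s\lambda'}}(\Gamma')\longrightarrow\cA_{s,C}(\Gamma).
\end{equation}
Observe that $\lambda'$ has no effect on the exponent.

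Let $H\le\Gamma$. An element of $\cA$ is {\it supported on\/} $H$ if it
lies in the closure of $\C H$. It is an {\it average over\/} $H$ if it
is a limit of real elements of $\C H$ whose coefficients sum to $1$.
An element $Y$ is {\it left\/ $H$-invariant\/} if $gY=Y$ for all
$g\in H$, and right invariance is defined likewise. A left
$H$-invariant average over $H$ is called the {\it projection\/} of $H$
and denoted by $P_H$. For finite $H$ it is the arithmetic mean.

The group $\Gamma$ has {\it strong property\/} (T) with respect to
$\cE$ if, for some $s>0$, the projection $P_\Gamma$ exists in
$\cA_{s,C}(\Gamma)$ for every $C$. From now on we omit the reference to
$\cE$. Throughout, $s$ is {\it small\/}: it lies below a bound that may
depend on $\cE$ and on the group, but {\it never on\/} $C$.

\begin{Lem}\label{av}
The following statements, and their images under\/ $*$, hold in\/ $\cA$.
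\begin{enumerate}
\item If\/ $a$ is an average over\/ $H$ and\/ $Y$ is left\/
$H$-invariant, then\/ $aY=Y$.
\item If\/ $a$ is supported on the normaliser of\/ $N$ and\/ $Y$ is
left\/ $N$-invariant, then so is\/ $aY$.
\item If\/ $P_H$ exists, it is unique, and\/ $P_H=P_H^*$.
\item Let\/ $G$ normalise two commuting subgroups\/ $N,N'$. If\/
$P_{GN}$ and\/ $P_{GN'}$ exist, their product is\/ $P_{GNN'}$.
\item If\/ $P_H$ exists and\/ $H$ is generated by a finite set\/
$\Sigma$, then\/ $1-P_H=\sum_{g\in\Sigma}(g-1)a_g$ with all\/ $a_g$
supported on\/ $H$.
\end{enumerate}
\end{Lem}

\begin{proof}
The first two claims follow by continuity. If $a,a'$ are projections of
$H$, then $a=a'^*a=a'^*$ by (1), which gives (3). In (4) the product is
left invariant under $GN$, and under $N'$ by (2). For (5), choose
$\mu\in\C H$ with coefficient sum $1$ and $\|\mu-P_H\|<1$. Then
$1-P_H=(1-\mu)(1-\mu+P_H)^{-1}$, and
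$1-\mu\in\sum_{g\in\Sigma}(g-1)\C H$.
\end{proof}

The next lemma is a form of de la Salle's local characterisation of
Kazhdan projections \cite{S2}.

\begin{Lem}\label{crit}
Fix\/ $s$. Suppose that for every\/ $C$ there is an average\/
$\mu\in\cA_{s,C}(\Gamma)$ with\/ $\|(g-1)\mu\|<1/2$ for all
generators\/ $g$. Then\/ $\Gamma$ has strong property {\rm(T)}.
\end{Lem}

\begin{proof}
Fix $C$, and take such a $\mu$ for $C'=C(1+1/s)$. We may assume that it
has finite support. Let $\pi$ be a representation on $X$ with constants
$(s,C)$, and let $\delta(\xi)$ be the maximum of $\|\pi(g)\xi-\xi\|$
over the generators. If $\delta(\xi)=1$, then $b(g)=\pi(g)\xi-\xi$ has
norm at most $Ce^{s|g|}/s$. Hence
$$ \tilde\pi(g)(\zeta,t)=\big(\pi(g)\zeta+tb(g),\,t\big) $$
is a representation on $X\oplus_2\C$ with constants $(s,C')$. Applying
$\tilde\pi((g-1)\mu)$ to $(0,1)$, we get
$\delta(\pi(\mu)\xi)\le\delta(\xi)/2$. By homogeneity this holds for
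all $\xi$. Also $\|\pi(\mu)\xi-\xi\|\le K\delta(\xi)$, with $K$
independent of $\pi$ and $\xi$. So the powers of $\mu$ converge in
$\cA_{s,C}(\Gamma)$, and their limit is left invariant.
\end{proof}


\section{Elementary groups}

In \S\S~3 and 4 the ring $R$ is as in Theorem~\ref{main}. In particular,
it is finitely generated and Noetherian. We write $e_{ij}(a)$ for the
elementary matrices, so that $[e_{ij}(a),e_{jl}(b)]=e_{il}(ab)$. For
$u\in R^\times$, let $h_{jo}(u)$ be the diagonal matrix with $u$ in
place $j$, $u^{-1}$ in place $o$, and $1$ elsewhere. It is a product of
elementary matrices.

For a set of indices $J$ and a subring $A$, the group $E(J,A)$ is
generated by the $e_{ij}(A)$ with $i,j\in J$. For disjoint sets $I,J$
and an additive subgroup $M\le R$, the abelian group $U(I,J;M)$ is
generated by the $e_{ij}(M)$ with $i\in I$, $j\in J$. For
$J=\{1,\ldots,r\}$ and $r\ge3$ we put
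$$ \Delta(r,R)=E(J,R)\,U(0,J;R)=E(r,R)\ltimes R^r. $$
Here $R^r$ is the {\it radical\/}, and $0$ occurs only as a row index.
The analogous group with columns in place of rows is isomorphic to
$\Delta(r,R^\op)$.

\begin{Lem}\label{index}
Let\/ $n\ge5$ and let\/ $\mb$ be an ideal of finite index in\/ $R$.
The matrices\/ $e_{ij}(\mb)$ generate a subgroup of finite index in\/
$E(n,R)$.
\end{Lem}

\begin{proof}
The normal closure $E(n,R,\mb^2)$ of the $e_{ij}(\mb^2)$ is generated by
the elements $e_{ji}(c)e_{ij}(ab)e_{ji}(-c)$, where $a,b\in\mb$ and
$c\in R$, see \cite{V1}. Writing $e_{ij}(ab)$ as a commutator shows that
they lie in our subgroup. The ring $A=R/\mb^2$ is finite, and
$E(n,R)/E(n,R,\mb^2)$ is an image of the Steinberg group $\St(n,A)$.
Since $A$ has stable rank $1$, this group embeds in the stable Steinberg
group \cite{vdK,ST}. By \cite[Theorem 5.1]{Mil} it is therefore a central
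extension of the finite group $E(n,A)$. It is perfect, hence finite by
Schur's theorem.
\end{proof}

\begin{Lem}\label{codim}
For every non-zero polynomial\/ $f$ over\/ $k$, the right ideal\/
$\sum_{i=1}^m f(x_i)R_m$ has finite index in\/ $R_m$.
\end{Lem}

\begin{proof}
One has $R_m=f(x_m)R_m+\sum_{0\le t<\deg f}R_{m-1}x_m^t$. Now use
induction on $m$.
\end{proof}


\section{Heisenberg estimates}

In this section $\Gamma$ is $E(r,R)$ or $\Delta(r,R)$, and $x$ is one of
the elements $x_1^{\pm1},\ldots,x_m^{\pm1}$. Let $W_\kappa$ be the space
of polynomials in $x$ of degree less than $\kappa$. Conjugation by
$h_{jo}(x^{-1})$ takes $e_{ij}(a)$ to $e_{ij}(ax)$. So Horner's rule gives
\begin{equation}\label{horner}
|e_{ij}(w)|=O(\kappa)\quad\text{for }w\in W_\kappa.
\end{equation}
A character $\chi$ of $W_{2\kappa}$ is {\it non-degenerate of size\/}
$\kappa$ if $(a,b)\mapsto\chi(ab)$ is a perfect pairing on $W_\kappa$.
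Fix distinct indices $i,j,l$ with $j,l\ne0$, and define an idempotent
$$ E_\chi=\Av_{w\in W_{2\kappa}}\overline{\chi(w)}\,e_{il}(w). $$

The first lemma rests on Kronecker's theorem on Hankel determinants.

\begin{Lem}\label{kron}
Let\/ $f$ be the product of all monic polynomials of degree at most\/
$\rho$, and\/ $z=e_{il}(f(x))$. There is a finite set of non-degenerate
characters, all of size greater than\/ $\rho$, such that\/
$z-1=\sum_\chi E_\chi(z-1)$.
\end{Lem}

\begin{proof}
Fix a non-trivial character $\psi$ of $k$. Every character of $k[x]$ has
the form $\psi\circ c$ with $c$ linear. Its restriction to $W_{2\kappa}$
is non-degenerate exactly when the matrix
$H_\kappa=(c(x^{a+b}))_{0\le a,b<\kappa}$ is invertible.

Suppose that $H_\kappa$ is singular for all $\kappa>\rho$. Let
$\nu\le\rho$ be maximal with $H_\nu$ invertible, allowing $\nu=0$. There
is a monic $g$ of degree $\nu$ with $c(gx^t)=0$ for $t<\nu$. Assume that
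$c(gx^t)\neq0$ for some $t$, and take the least one. In the basis
$1,\ldots,x^{\nu-1},g,\ldots,gx^{t-\nu}$ the form $H_{t+1}$ is the direct
sum of $H_\nu$ and an invertible anti-triangular matrix. This
contradicts the choice of $\nu$. Thus $c$ vanishes on $gk[x]$, and
$c(f)=0$.

So every $c$ with $c(f)\ne0$ has a least $\kappa>\rho$ with $H_\kappa$
invertible. Consider the set of functionals agreeing with $c$ on
$W_{2\kappa}$. These sets are open, any two are equal or disjoint, and
finitely many of them cover the compact set $\{c:c(f)\ne0\}$. Their
indicator functions are the Fourier transforms of the required $E_\chi$.
\end{proof}

The second lemma is the basic estimate of \cite{La2}, written for
Heisenberg groups.

\begin{Lem}\label{heis}
Let\/ $\chi$ be non-degenerate of size\/ $\kappa$, and put\/
$U=e_{ij}(W_\kappa)$, $V=e_{jl}(W_\kappa)$. Both\/ $P_UE_\chi P_V$ and\/
$P_VE_\chi P_U$ have norm at most\/ $c_0C^2q^{-\alpha\kappa/2}$.
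\end{Lem}

\begin{proof}
Take a unit vector $\xi_0$ and a unit functional $\eta_0$ in one of the
representations. Put $\xi=E_\chi P_V\xi_0$ and $\eta=\eta_0\circ P_U$.
For $a,b\in W_\kappa$,
$$ \eta(\xi)=\eta\big(e_{ij}(a)e_{jl}(b)\xi\big)=
\chi(ab)\,\big(\eta\circ e_{jl}(b)\big)\big(e_{ij}(a)\xi\big). $$
Average over $a$ and $b$. By \eqref{fourier} and \eqref{horner} we get
$|\eta(\xi)|\le c_0q^{-\alpha\kappa}C^2e^{O(s\kappa)}$, which suffices
for small $s$. The other order follows by applying $*$.
\end{proof}

These gains multiply along a chain of conjugates.

\begin{Lem}\label{chain}
Let\/ $o\notin\{0,i,j,l\}$, $\tau\in R^\times$ and\/
$h=h_{jo}(\tau^{-1})$. Let\/ $\chi$ be non-degenerate of size\/ $\kappa$,
and\/ $W=W_\kappa$. Put
$$ U_t=e_{ij}(W\tau^t),\qquad V_t=e_{jl}(\tau^{-t}W),\qquad 1\le t\le D. $$
Suppose that\/ $A$ is right invariant under all\/ $U_t$ and\/ $Y$ is left
invariant under all\/ $V_t$, or the same with\/ $U_t$ and\/ $V_t$
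interchanged. Suppose also that\/ $A$ is right invariant under\/
$e_{il}(W\tau^{-t}W)$ for\/ $1\le t\le D$. Then
$$ \|AE_\chi Y\|\le
\big(c_0C^4e^{2s|h|}q^{-\alpha\kappa/2}\big)^D\,\|A\|\,\|Y\|. $$
\end{Lem}

\begin{proof}
Let $Z$ be the finite group generated by the $e_{il}(W\tau^{-t}W)$. It
commutes with all $U_t$ and $V_t$, and contains $[U_t,V_{t'}]$ for
$t<t'$. In the first case we therefore have
\begin{align*}
AE_\chi Y&=AP_ZE_\chi\,P_{U_D}\cdots P_{U_1}\,P_{V_D}\cdots P_{V_1}Y\\
&=A\,(P_{U_D}E_\chi P_{V_D})\cdots(P_{U_1}E_\chi P_{V_1})\,Y.
\end{align*}
With $U,V$ as in Lemma~\ref{heis}, put $\beta=P_UE_\chi P_V$. Then
$P_{U_t}E_\chi P_{V_t}=h^t\beta h^{-t}$, so the last expression equals
$Ah^D(\beta h^{-1})^DY$. Its norm is at most
$(\|h\|\,\|h^{-1}\|\,\|\beta\|)^D\|A\|\,\|Y\|$. In the second case use
the product $(P_{V_1}E_\chi P_{U_1})\cdots(P_{V_D}E_\chi P_{U_D})$.
\end{proof}


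\section{One variable}

Put $T=k[y^{\pm1}]$. For $r\ge3$ the group $L=E(r,T)=\SL(r,T)$ is a
lattice in $\SL(r,k((y)))\times\SL(r,k((y^{-1})))$. De la Salle \cite{S1}
proved that lattices in products of simple groups of higher rank over
non-archimedean local fields have strong property (T) with respect to
every class of non-trivial type. Thus $P_L$ exists.

Let $N_D$ be the finite subgroup of the radical of $\Delta(r,T)$
consisting of the rows with entries in $\sum_{|t|\le D}ky^t$.

\begin{Lem}\label{one}
The group\/ $\Delta(r,T)$ has strong property {\rm(T)}. Its projection
is the limit of\/ $P_{N_D}P_L$, and also of\/ $P_LP_{N_D}$.
\end{Lem}

\begin{proof}
Let $N_{D-1}\le N\le N_D$ and $Z=e_{0l}(ky^{\pm D})$. We claim that
\begin{equation}\label{step}
\|P_N(1-P_Z)P_L\|=O(q^{-\alpha D/8}).
\end{equation}
By symmetry take the sign $+$. Choose $j,o$ so that $0,j,l,o$ are
distinct. Fix a large $\kappa$, and let $D\ge2\kappa$. Put
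$d=h_{lo}(y^{D-\kappa+1})\in L$ and $A=P_Nd^{-1}$. By \eqref{horner},
$\|A\|\le Ce^{O(sD)}$.

Conjugation by $d$ takes $Z$ to $e_{0l}(ky^{\kappa-1})$. The element $A$
is right invariant under $e_{0l}(ky^t)$ for $-D\le t\le\kappa-2$, and
under $e_{0j}(ky^t)$ for $|t|<D$. Hence
$$ P_N(1-P_Z)P_L=\sum_\chi AE_\chi P_L, $$
where $x=y$ and $\chi$ runs over the characters of $W_{2\kappa}$ trivial
on $W_{\kappa-1}$ but not on $W_\kappa$. All of them are non-degenerate.
Apply Lemma~\ref{chain} with $\tau=y^\kappa$ to a chain of length
$\lfloor D/\kappa\rfloor-1$. Here $|h|=O(\kappa)$. For small $s$ we have
$e^{2s|h|}\le q^{\alpha\kappa/8}$ and $\|A\|\le Cq^{\alpha D/8}$.
Choosing $\kappa$ with $c_0C^4\le q^{\alpha\kappa/8}$ gives \eqref{step}.

One passes from $N_{D-1}$ to $N_D$ by adjoining $2r$ groups $Z$. So
$P_{N_D}P_L$ converges, and the limit is left invariant under the
radical. The group $L$ is generated by the $e_{jl}(k)$ and
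$e_{jl}(ky^{\pm1})$. Each of these normalises one of the groups
$N=N_{D-1}e_{0l}(ky^{\pm D})$, and hence fixes $P_NP_L$ on the left. By
\eqref{step} it fixes the limit. The second formula follows by
applying $*$.
\end{proof}


\section{Adjoining a variable: convergence}

In this section and the next, $R'$ is a skew Laurent algebra of length
$m-1$, with variables $x_1,\ldots,x_{m-1}$, and $R=R'[y^{\pm1};\sigma]$.
We assume that, for some $b\ge12$, all the groups $\Delta(r',R')$ with
$r'\ge b$ have strong property (T). We work in
$\cA=\cA_{s,C}(\Delta(r,R))$, where $r\ge2b$, and fix a partition
$$ \{1,\ldots,r\}=B\sqcup B',\qquad |B|,|B'|\ge b. $$
Put $G=E(B,R')$ and $L_J=E(J,T)$. For a subgroup $V$ of the module of
rows $R^B$, let $V^I\le U(I,B;R)$ consist of the matrices whose
$I\times B$ block has all its rows in $V$.

\begin{Lem}\label{exist}
There is one\/ $s>0$ such that, for every\/ $C$, all the following
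subgroups have projections:
\begin{enumerate}
\item $G\,U(I,B;M)$, for a finitely generated right\/ $R'$-submodule\/
$M\le R$;
\item $L_J\,U(I,J;M)$, for a finitely generated right\/ $T$-submodule\/
$M\le R$, where\/ $|J|\ge3$ and\/ $J\subseteq B$ or\/ $J\subseteq B'$;
\item $L_IV^I$, for a finitely generated left\/ $T$-submodule\/
$V\le R^B$, where\/ $I\subseteq B'$ and\/ $|I|=3$.
\end{enumerate}
\end{Lem}

\begin{proof}
By Lemma~\ref{av}(4) we may assume that the modules are cyclic, and that
$I=\{i\}$ in (1) and (2). For $M=wR'$ the group in (1) is the image of
$\Delta(|B|,R')$ under the homomorphism that puts $wu$ in row $i$, for
$u$ in the radical. Choose $o\in B'\setminus\{i\}$. The image of $u$ is
the commutator of $e_{io}(w)$ with the matrix having $u$ in row $o$.
So this homomorphism increases lengths to at most $\lambda|g|+\lambda'$,
where only $\lambda'$ depends on $w$. Now apply \eqref{functor}. The other
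two cases follow in the same way from Lemma~\ref{one} and its transpose.
\end{proof}

We write $Q(I;M)$ for the projection in (1). By Lemma~\ref{av}(4) these
projections commute.

Let $\rho$ be a positive integer, to be chosen later, and let $f$ be the
polynomial of Lemma~\ref{kron}. By Lemma~\ref{codim} the right ideal
$\ma=\sum_{t<m}f(x_t)R'$ has finite index. Let $F\le R'$ be the span of
all words of length at most $\ell$ in the $x_t^{\pm1}$, where $\ell$
exceeds both $\dim R'/\ma$ and the sizes of the characters in
Lemma~\ref{kron}. A cyclic module of dimension less than $\ell$ is spanned
by the images of its generator under words of length at most $\ell$, for
any generating set of the algebra. Hence
\begin{equation}\label{span}
Fy^t+\ma y^t=y^tF+\ma y^t=R'y^t\qquad\text{for all }t\in\Z.
\end{equation}

For $i\notin B$ and $t\in\Z$, consider the groups
$$ N^0_{it}=U(i,B;\ma y^t)\le N_{it}=U(i,B;R'y^t). $$
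Let $\Omega_{it}$ be the set of left $N^0_{it}$-invariant $Y\in\cA$ with
$\sum_{g\in N_{it}/N^0_{it}}gY=0$. We say that $A$ {\it screens row\/} $i$
if $A\Omega_{it}=0$ for all $t$. We need four properties of this notion.
\par\smallskip
(S1) The elements screening row $i$ form a closed left ideal.
\par\smallskip
(S2) If $A$ screens row $i$, so does $Aa$ for every $a$ supported on a
subgroup normalising all $N^0_{it}$ and $N_{it}$.
\par\smallskip
(S3) An element that is right invariant under $U(i,B;FT)$, or under
$U(i,B;TF)$, screens row $i$.
\par\smallskip
(S4) $Q(i;\ma y^t)-Q(i;R'y^t)\in\Omega_{it}$.
\par\smallskip\noindent
The first is clear, the second holds because $a\Omega_{it}\subseteq
\Omega_{it}$, and the third follows from \eqref{span}. For the fourth,
the mean of $gQ(i;\ma y^t)$ over $N_{it}/N^0_{it}$ is a left invariant
average over $GN_{it}$, so it equals $Q(i;R'y^t)$.

Put $M_D=\sum_{|t|\le D}R'y^t$.

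\begin{Lem}\label{conv}
If\/ $\rho$ is large enough, depending on\/ $C$, the following holds.
Let\/ $I\subseteq B'\cup\{0\}$ with\/ $|I|\le6$, and\/ $Q_D=Q(I;M_D)$.
Suppose that\/ $A,Y\in\cA$ satisfy two conditions for each\/ $i\in I$.
\par\smallskip
{\rm(a)} $A$ or\/ $Y^*$ screens row\/ $i$.
\par\smallskip
{\rm(b)} For some\/ $j\in B'\setminus\{i\}$, either
\par
\quad $\bullet$ $j\in I$, and\/ $A$ is right invariant or\/ $Y$ is left
invariant under\/ $U(i,j;FT)$, or
\par
\quad $\bullet$ $A$ is right invariant under\/ $U(j,B;R)$ and\/ $Y$ is
left invariant under\/ $U(i,j;FT)$.
\par\smallskip\noindent
Then\/ $AQ_DY$ converges. The limit has norm at most\/
$K_0\|A\|\,\|Y\|$, with\/ $K_0$ independent of\/ $A$ and\/ $Y$.
\end{Lem}

\begin{proof}
Below, $K$ denotes constants independent of $\rho$ and $D$, and $K_\rho$
denotes constants independent of $D$. Both may depend on $C$. Assume that
$\|A\|,\|Y\|\le1$.

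For $o\in B'\setminus I$, the matrix $d=\prod_{l\in B}h_{lo}(y)$
normalises $G$, and
\begin{equation}\label{shift}
Q(i;My^t)=d^{-t}Q(i;M)d^t\qquad\text{for }i\in I.
\end{equation}
Thus $Q_D=d^D(Q_0d^{-1})^{2D}Q_0d^D$, and $\|Q_{D-1}\|\le K^D$ for $D\ge1$.

The projection $Q_D$ is the product of $Q_{D-1}$ and the
$Q(i;R'y^{\pm D})$. So $A(Q_{D-1}-Q_D)Y$ is a sum of $2|I|$ terms
$$ A\,\Pi\,Q_{D-1}\big(1-Q(i;R'y^{\pm D})\big)Y, $$
where $\Pi$ is a product of some of the other factors. All these
projections commute. Hence, by (a) and (S4), we may replace $R'$ by $\ma$
in the bracket. Telescoping again over the generators of $\ma$, we get
at most $12m$ terms
$$ S=A\,\Pi\,Q_{D-1}\big(P_G-Q(i;f(x)R'y^{\pm D})\big)Y, $$
where $x\in\{x_1,\ldots,x_{m-1}\}$. By \eqref{shift} the new products
$\Pi$ have norm at most $K_\rho K^D$.

Consider one term $S$, and the index $j$ given by (b). Applying $*$ if
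necessary, we may assume that $Y$ is left invariant under $U(i,j;FT)$.
Replacing $y$ by $y^{-1}$ if necessary, we take the sign $+$. Choose
$o\in B'\setminus(I\cup\{j\})$ in the definition of $d$, and fix $l\in B$.
The group $G\,U(i,B;f(x)R')$ is generated by $G$ and $z=e_{il}(f(x))$.
By Lemma~\ref{av}(5),
$$ P_G-Q(i;f(x)R')=P_G(z-1)a, $$
with $a$ supported on that group. Now \eqref{shift} and Lemma~\ref{kron}
give
$$ S=\sum_\chi A_1E_\chi Y_1,\qquad A_1=A\,\Pi\,Q_{D-1}d^{-D},\qquad
Y_1=(z-1)a\,d^DY. $$
Both $A_1$ and $Y_1$ have norm at most $K_\rho K^D$.

The elements $z$, $a$ and $d$ commute with $U(i,j;R)$, so $Y_1$ is left
invariant under $U(i,j;FT)$. The element $A\,\Pi\,Q_{D-1}$ is right
invariant under $U(\{i,j\},B;M_{D-1})$. This is clear if $j\in I$, and
otherwise it follows from (b) and Lemma~\ref{av}(2). So $A_1$ is right
invariant under $e_{il}(R'y^{-t})$ and $e_{jl}(R'y^{-t})$ for $1\le t\le D$.
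Lemma~\ref{chain}, with $\tau=y$, yields
$$ \|S\|\le K_\rho\big(Kq^{-\alpha\rho/2}\big)^D. $$
It remains to choose $\rho$ with $Kq^{-\alpha\rho/2}\le1/2$, and to sum
over $D$.
\end{proof}

From now on we fix such a $\rho$.


\section{Adjoining a variable: invariance}

An element of $U(I,B;R)$ placed next to $Q_D$ disappears in the limit.
It does not follow that the limit is invariant, because $A$ and $Y$ have
infinite support and the $Q_D$ are not known to be bounded. In this
section we obtain genuine invariance.

For $S\subseteq B'$ put $H_S=G\,E(S,R)\,U(S,B;R)$.

\begin{Lem}\label{seed}
For each six-element set\/ $S\subseteq B'$ there is an average\/
$\Lambda_S$ over\/ $H_S$ with the following properties.
\begin{enumerate}
\item $\Lambda_S$ is right invariant under\/ $U(j,B;R)$ for some\/ $j\in S$.
\item $\Lambda_S$ commutes with all\/ $Q(I';M)$ such that\/
$I'\cap S=\emptyset$.
\item $\Lambda_S$ and\/ $\Lambda_{S'}$ commute if\/ $S\cap S'=\emptyset$.
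\end{enumerate}
\end{Lem}

\begin{proof}
Write $S=I\sqcup J$ with $|I|=|J|=3$, and put $Q_D=Q(S;M_D)$. Let
$\gamma_I$ be the projection of $L_JU(I,J;FT)$, and $\pi_I(V)$ that of
$L_IV^I$. Put $\pi_I=\pi_I((TF)^B)$. Define $\gamma_J$, $\pi_J(V)$ and
$\pi_J$ by interchanging $I$ and $J$. Note that $L_JU(I,J;R)$
centralises $U(I,B;R)$.

Suppose that $A$ screens the rows in $I$ and $Y^*$ screens the rows in
$J$. By (S2) and Lemma~\ref{conv} the limit
$$ \Phi(A,Y)=\lim_{D\to\infty}A\,\gamma_I\,Q_D\,\gamma_J\,Y $$
exists, and $\Phi$ is a bounded bilinear map. For $g\in U(I,B;R)$ we have
$\Phi(Ag,Y)=\Phi(A,Y)$.

Now let $A$ also be right $L_I$-invariant. For cyclic $V$,
Lemma~\ref{one} shows that $A\pi_I(V)$ is a limit of elements $AP_N$,
with finite $N\le U(I,B;R)$. So $A\pi_I(V)$ again screens the rows in
$I$, it is right $L_I$-invariant, and
\begin{equation}\label{absorb}
\Phi(A\pi_I(V),Y)=\Phi(A,Y).
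\end{equation}
By Lemma~\ref{av}(4) and induction, this holds for every finitely
generated $V$. The symmetric statement holds in the second argument.

By (S3) we can define $\Lambda_S=\Phi(\pi_I,\pi_J)$. By \eqref{absorb}
it equals $\Phi(\pi_I(V),\pi_J)$ for every $V\supseteq(TF)^B$. Hence it
is left invariant under $L_IU(I,B;R)$. Symmetrically, it is right
invariant under $L_JU(J,B;R)$. This proves (1).

Let $S'\cap S=\emptyset$. We claim that {\it if\/ $Z$ is supported on\/
$H_{S'}$ and commutes with all\/ $Q_D$, then it commutes with\/}
$\Lambda_S$. The group $H_{S'}$ centralises $E(S,R)$, and normalises
$U(i,B;M)$ for $i\in S$ and every right $R'$-submodule $M$. Thus
$Z\Lambda_S$ is left invariant under $L_IU(I,B;R)$. Also $\pi_IZ$ screens
the rows in $I$ and is right $L_I$-invariant. By \eqref{absorb},
$$ Z\Lambda_S=\pi_IZ\Lambda_S=\Phi(\pi_IZ\pi_I,\pi_J)=\Phi(\pi_IZ,\pi_J). $$
Symmetrically, $\Lambda_SZ=\Phi(\pi_I,Z\pi_J)$. These two limits agree,
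since $Z$ commutes with $\gamma_IQ_D\gamma_J$. This proves the claim.

Taking $Z\in G$, we see that $\Lambda_S$ commutes with $G$. Let
$Q=Q(I';M)$ with $I'\cap S=\emptyset$. By Lemma~\ref{av}(2), the element
$\Lambda_SQ$ is left invariant under $G\,U(I',B;M)$, and $Q\Lambda_S$ is
right invariant under it. So $\Lambda_SQ=Q\Lambda_SQ=Q\Lambda_S$, which
is (2). Finally, (2) for $S'$ allows us to take $Z=\Lambda_{S'}$ in the
claim, which gives (3).
\end{proof}

\begin{The}\label{radical}
Under the assumptions of\/ {\rm\S~6}, for small\/ $s$ and every\/ $C$,
the algebra\/ $\cA_{s,C}(\Delta(r,R))$ contains an average that is left
invariant under the radical.
\end{The}

\begin{proof}
Abbreviate $N(J)=U(0,J;R)$. Choose disjoint six-element sets
$S_1,S_2\subseteq B'$, and put $\Lambda_\nu=\Lambda_{S_\nu}$ and
$Q_D=Q(0;M_D)$. Let $\omega$ be the projection of $L_BU(0,B;FT)$. This
group centralises $N(B')$.

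Let $Y$ be any average that is left invariant under $U(0,B';FT)$. By (S3)
and Lemma~\ref{seed}(1), the pair $(\Lambda_\nu,\omega Y)$ satisfies the
conditions of Lemma~\ref{conv} for $I=\{0\}$. So the limit
$$ \Psi_\nu=\lim_{D\to\infty}\Lambda_\nu Q_D\,\omega Y=
\lim_{D\to\infty}Q_D\Lambda_\nu\,\omega Y $$
exists. The second expression, which comes from Lemma~\ref{seed}(2),
shows that it is left $N(B)$-invariant.

First take for $Y$ the projection of $L_{B'}U(0,B';FT)$. We conclude that
a left $N(B)$-invariant average exists. Interchanging $B$ and $B'$, we
also get a left $N(B')$-invariant average.

Now take this last average for $Y$. The group $N(B'\setminus S_\nu)$
commutes with $\Lambda_\nu$, $Q_D$ and $\omega$. So $\Psi_\nu$ is left
invariant under
$$ N_\nu=N\big(\{1,\ldots,r\}\setminus S_\nu\big). $$
By Lemma~\ref{seed}(3) we have $\Lambda_2\Psi_1=\Lambda_1\Psi_2$. Since
$H_{S_2}$ normalises $N_1$, the left-hand side is left $N_1$-invariant.
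Likewise the right-hand side is left $N_2$-invariant. Together $N_1$ and
$N_2$ generate the radical.
\end{proof}


\section{From the radicals to the whole group}

\begin{The}\label{whole}
Let\/ $R$ be as in Theorem~{\rm\ref{main}}, and\/ $r\ge3$. Suppose that
the conclusion of Theorem~{\rm\ref{radical}} holds for\/ $\Delta(r,R)$
and\/ $\Delta(r,R^\op)$. Then\/ $\Gamma=E(n,R)$ has strong property
{\rm(T)} for all\/ $n\ge2r+1$.
\end{The}

We work in $\cA_{s,C}(\Gamma)$. Split $\{1,\ldots,n\}$ into non-empty
sets $I_1,I_2,I_3$ with $|I_1|=|I_3|=r$. Put $J=I_1\cup I_2$ and
$J'=I_2\cup I_3$.

Let $\theta$ be an average over the normaliser of a subgroup $N$. An
{\it $N$-lift of\/} $\theta$ is a left and right $N$-invariant average $A$
such that $AY=\theta Y$ for all left $N$-invariant $Y$, and $YA=Y\theta$
for all right $N$-invariant $Y$. Any two $N$-lifts $A,A'$ of $\theta$
satisfy
\begin{equation}\label{square}
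A^2=A\theta=AA'=\theta A'=A'^2.
\end{equation}
In particular, $A^2$ commutes with every $g$ that normalises $N$ and
commutes with $\theta$.

\begin{Lem}\label{two}
There are averages\/ $A_\pm,A'_\pm$, averages\/ $Y_\pm$ over\/ $E(J,R)$,
and averages\/ $Y'_\pm$ over\/ $E(J',R)$, such that
\begin{enumerate}
\item $A_\pm Y_\pm=A'_\pm Y'_\pm$;
\item $A_\pm$ commute with\/ $E(J,R)$, and\/ $A'_\pm$ with\/ $E(J',R)$;
\item $A_+$, $A_-$, $A'_+$, $A'_-$ are left and right invariant under\/
$U(J,I_3;R)$, $U(I_3,J;R)$, $U(I_1,J';R)$, $U(J',I_1;R)$, respectively.
\end{enumerate}
\end{Lem}

\begin{proof}
We treat the sign $+$. For the other sign interchange rows and columns.

If $\Psi$ is an average on $\Delta(r,R)$ left invariant under the radical,
then $\Theta=\Psi^*\Psi$ is invariant under it on both sides. For $i\in J$,
let $\Theta_i$ be its image in $\cA$ under the isomorphism onto
$E(I_3,R)\,U(i,I_3;R)$. Let $\theta$ be its image under the map onto
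$E(I_3,R)$ that kills the radical. Then $\Theta_i$ is a
$U(i,I_3;R)$-lift of $\theta$.

Let $\emptyset\ne I\subseteq J$. Take a product of $n$ factors $\Theta_i$
with $i\in I$, in which each $i\in I$ occurs. By Lemma~\ref{av}(2) it is a
$U(I,I_3;R)$-lift of $\theta^n$. Its square $a(I)$ is a lift of
$\theta^{2n}$, and commutes with $E(I,R)$ by \eqref{square}. In the same
way, $\Delta(r,R^\op)$ provides an average $\theta'$ over $E(I_1,R)$ and,
for $I\subseteq J'$, a $U(I_1,I;R)$-lift $a'(I)$ of $\theta'^{2n}$ that
commutes with $E(I,R)$.

The element $a'(I_2)$ is supported on $E(J,R)$, so it commutes with
$a(J)$. Likewise $a(I_2)$ commutes with $a'(J')$. Let $N$ be the block
upper unitriangular group for $I_1,I_2,I_3$. Then both $a(J)a'(I_2)$ and
$a'(J')a(I_2)$ are $N$-lifts of $\theta^{2n}\theta'^{2n}$. By
\eqref{square},
$$ a(J)^2\,a'(I_2)^2=a'(J')^2\,a(I_2)^2. $$
These four squares are $A_+,Y_+,A'_+,Y'_+$.
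\end{proof}

\begin{proof}[Proof of Theorem~$\ref{whole}$]
Put $A=A_+A_-$ and $Y=Y_+Y_-$, and define $A',Y'$ likewise. The average
$\Xi=A_+Y_+A_-Y_-$ satisfies
$$ \Xi^t=A^tY^t=A'^tY'^t\qquad\text{for all }t. $$
Choose $\varepsilon>0$ with $\varepsilon\|Y\|<1$ and $\varepsilon\|Y'\|<1$.

Let $i,l\in J$ be distinct, $j\in I_3$, and $x\in\{x_1,\ldots,x_m\}$. Let
$\chi$ be non-degenerate of size $\kappa$. In the notation of
Lemma~\ref{heis},
$$ E_\chi A=A_+\,(P_UE_\chi P_V)\,A_-. $$
So there is a $\rho$ such that $\|E_\chi A\|\le\varepsilon$ whenever
$\kappa>\rho$. The idempotent $E_\chi$ commutes with $A$. Hence
$\|E_\chi A^t\|\le\varepsilon^t$. With $f$ as in Lemma~\ref{kron}, we obtain
\begin{equation}\label{decay}
\|(g-1)A^t\|=O(\varepsilon^t)
\end{equation}
for $g=e_{il}(f(x))$.

Since $A$ commutes with $E(J,R)$, the elements of $E(J,R)$ satisfying
\eqref{decay} form a normal subgroup. It contains all $e_{il}(\mb)$ with
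$i,l\in J$, where $\mb$ is the ideal generated by $f(x_1),\ldots,f(x_m)$.
By Lemma~\ref{codim} this ideal has finite index. Taking $\rho$ large
enough for $A'$ too, we get the same statement for $A'$ and $J'$.

Let $\Gamma_0$ be the subgroup of all $g\in\Gamma$ with
$\|(g-1)\Xi^t\|\to0$. It contains $e_{il}(\mb)$ whenever $i,l\in J$ or
$i,l\in J'$. Taking commutators through an index in $I_2$, we see that it
contains all $e_{il}(\mb^2)$. By Lemma~\ref{index} it has finite index.

Let $\nu$ be the arithmetic mean of a set of representatives of
$\Gamma/\Gamma_0$. For $g\in\Gamma$, the element $(g-1)\nu$ is a finite
linear combination of elements $g'(g_0-1)$ with $g_0\in\Gamma_0$.
Therefore $\|(g-1)\nu\,\Xi^t\|\to0$. As $C$ was arbitrary,
Lemma~\ref{crit} applies.
\end{proof}


\section{Proof of Theorem 1, and applications}

\begin{proof}[Proof of Theorem~$\ref{main}$]
Put $b_0=12$ and $b_m=4b_{m-1}+1$, so that $b_m=(37\cdot4^m-1)/3$. We
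claim that $\Delta(r,R_m)$ has strong property (T) for every skew Laurent
algebra $R_m$ of length $m$ and all $r\ge b_m$.

For $m=0$ the group is finite. Let $m>0$. The algebra $R_m^\op$ is also
skew Laurent of length $m$. By induction, Theorem~\ref{radical} applies
to both algebras for $r\ge2b_{m-1}$. By Theorem~\ref{whole}, the group
$E(r,R_m)$ has a projection $P$ for $r\ge b_m$. If $\Psi$ is the average
of Theorem~\ref{radical}, then $P\Psi$ is the projection of
$\Delta(r,R_m)$. This proves the claim.

Now let $r=b_m$ and write $R=\sum_tw_tR_m$, a finite sum. Multiplying
rows on the left by $w_t$ defines homomorphisms
$\Delta(r,R_m)\to\Delta(r,R)$. By Lemma~\ref{av}(4), the product of the
images of the projection is left invariant under $R^r$. The same applies
to $R^\op$. Since $2b_m+1\le25\cdot4^m$, Theorem~\ref{whole} completes
the proof.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{poly}$]
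The group $H$ has a subgroup of finite index with a subnormal series of
$m$ infinite cyclic factors. Its group algebra is skew Laurent of
length $m$.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{exp}$]
Here $m=3$, so $\Gamma=E(n,\F_p[H])$ has strong property (T). Let $x,y$
be the standard generators of $H$. The matrices $h_{12}(x)$, $h_{13}(y)$
and $e_{14}(1)$ generate the wreath product $\F_p\wr H$. This group is
soluble but not virtually nilpotent-by-abelian. By the
Lie--Kolchin--Mal'cev theorem it is not linear.

Let $\gamma$ generate $\F_{p^e}^\times$, and let $\zeta$ have order $d$.
Send $x$ to $\operatorname{diag}(1,\zeta,\ldots,\zeta^{d-1})$. Send $y$ to
the cyclic shift with one non-zero entry replaced by $\gamma$. This
defines a surjection $\F_p[H]\to M(d,\F_{p^e})$, and hence a surjection
$\Gamma\to\SL(nd,\F_{p^e})$.

Finally, let $X\in\cE$, let $\Sigma$ be a finite symmetric generating set
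of $\Gamma$, and let $\bar\Gamma$ be any finite quotient. Then $\Gamma$
acts isometrically on $\ell^2(\bar\Gamma;X)\in\cE$, and $P_\Gamma$ acts as
the mean. By the image of Lemma~\ref{av}(5) under $*$, every
$\varphi:\bar\Gamma\to X$ satisfies
$$ \sum_{u\in\bar\Gamma}\big\|\varphi(u)-\Av\varphi\big\|^2\le
K\sum_{g\in\Sigma}\sum_{u\in\bar\Gamma}\|\varphi(gu)-\varphi(u)\|^2, $$
with $K$ independent of $\bar\Gamma$. This is expansion with respect
to $X$.
\end{proof}


\section{What remains}

Our proof is confined to positive characteristic. It relies on the finite
groups $e_{ij}(W_\kappa)$, and on the fact that $\SL(r,k[y^{\pm1}])$ is a
lattice. Neither is available over $\Z[y^{\pm1}]$, and we have not
settled the following case, even for $H=\Z$.

\begin{prob}
Decide whether\/ $E(n,\Z[H])$ has strong property (T) for a polycyclic
group\/ $H$ and large\/ $n$.
\end{prob}

The bound on $n$ is exponential in $m$ because each inductive step uses
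several blocks of the previous size. We have no evidence that $n$ must
grow at all.

\begin{prob}
Prove Theorem~\ref{main} with a bound on\/ $n$ independent of\/ $m$.
\end{prob}

Corollary~\ref{exp} covers only some pairs of rank and field. The group
algebra over $\F_p$ of the Baumslag--Solitar group
$\langle x,y\mid yxy^{-1}=x^p\rangle$ maps onto $M(d,\F_p)$ for every $d$.
It is a skew Laurent extension of a ring that is not finitely generated,
so our induction does not apply to it.

\begin{prob}
Extend Corollary~\ref{poly} to finitely generated soluble groups of
finite rank.
\end{prob}


\end{document}
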